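# Optimal discretization of $L_p$ norms for $p>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>2$, a sum of $p$th powers of linear forms in $n$ variables can be approximated within $1\pm\varepsilon$ by reweighting $O_p(\varepsilon^{-2}n^{p/2})$ of its terms. Prescribed linear constraints can be preserved exactly. We prove a matching lower bound for $n^{-1/2}\le\varepsilon\le1/2$. In this range, this determines the dependence on the accuracy in the discretization theorem of Pellegrino and Teixeira.

## 1. Results

Fix $p>2$. For linear forms $a_1,\dots,a_N$ on an $n$-dimensional real or complex space, write $F_w(y)=\sum_iw_i|a_i(y)|^p$ and $F=F_{\mathbf 1}$. Let $S_p(n,\varepsilon)$ be the least $m$ such that every family admits weights $w\ge0$, at most $m$ of them nonzero, with
$$(1-\varepsilon)F\le F_w\le(1+\varepsilon)F.\tag{1}$$

**Previous results.** Bourgain, Lindenstrauss and Milman [BLM] obtained the bound $C_{p,\varepsilon}n^{p/2}\log(2n)$. Schechtman [S] obtained $C_p\varepsilon^{-2}n^{p/2}$ for even integers $p$. For general $p>2$ the best results are the following.

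- Pellegrino and Teixeira [PT, Theorem A] obtain $C_{p,\sigma}\varepsilon^{-2-\sigma}n^{p/2}+128(s+1)$ for every $\sigma>0$, while preserving $s$ linear constraints. Dai and Kosov [DK] prove an equal-weight version with $C_{p,\varepsilon}n^{p/2}$ points, under a Nikol'skii inequality.
- Song and Zhang [SZ] obtain $C_p\varepsilon^{-2}n^{p/2}\big(1+\log(2n)/t^{p-2}\big)$, where $t=\log(2\sqrt{\log(2n)}/\varepsilon)$.
- For non-even $p$ and $n\ge C_p\log(2/\varepsilon)$, [SZ] gives the lower bound $\varepsilon^{-2}n^{p/2}/\operatorname{polylog}(1/\varepsilon)$. For even $p$, it gives $S_p\asymp_p\min\{\varepsilon^{-2}n^{p/2},\varepsilon^{-1}n^{(p+1)/2},n^p\}$.

We remove the extra factors from both the upper and the lower bounds.

**Theorem 1.** Let $p>2$, $0<\theta\le1$ and $0<\varepsilon<1$. For any forms $a_i$ and costs $c_i\in\mathbb R^s$, there are weights $w\ge0$ satisfying (1), $\sum_iw_ic_i=\sum_ic_i$, and
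$$|\operatorname{supp}w|\le\max\{C_{p,\theta}\,\varepsilon^{-2}n^{p/2},\ (1+\theta)s\}.$$

**Theorem 2.** For every $p>2$ and $n^{-1/2}\le\varepsilon\le1/2$, we have $S_p(n,\varepsilon)\asymp_p\varepsilon^{-2}n^{p/2}$.

Linearly independent costs show that $s$ terms can be necessary. The formula of [SZ] shows that, for even $p$, the threshold $n^{-1/2}$ cannot be lowered in order.

**Corollary 3.** Let $0<\varepsilon<1$ and $m=\lceil C_p\varepsilon^{-2}n^{p/2}\rceil$. Every $n$-dimensional subspace of $L_p$ embeds in $\ell_p^m$ with distortion $1+\varepsilon$. Every operator $T$ with $n$-dimensional domain satisfies $\pi_p(T)\le(1+\varepsilon)\pi_p^{(m)}(T)$, where $\pi_p^{(m)}$ is the $p$-summing norm computed with $m$ vectors.

Theorem 2 concerns reweighting. We make no claim that the dependence on $\varepsilon$ in Corollary 3 is optimal.

The upper bounds come from a dimension-free discrepancy theorem.

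**Theorem 4.** Let $a_1,\dots,a_M$ lie in a real Euclidean unit ball, let $W\ge1$, and put
$$K=\Big\{y:\ |y|\le1,\ \sum_i|\langle a_i,y\rangle|^p\le W\Big\}.$$
Let $\beta>0$. Every subspace of $\mathbb R^M$ of dimension at least $\beta M$ contains a point $\chi\in[-1,1]^M$ with at least $\beta M/2$ coordinates equal to $\pm1$ and
$$\sup_{y\in K}\Big|\sum_i\chi_i|\langle a_i,y\rangle|^p\Big|\le C_{p,\beta}\sqrt W .$$

**Method.** The proof in [PT] counts approximations of $(\langle a_i,y\rangle)_i$ at all resolutions, and each count involves $\log W$. We count only approximate level sets, at a cost independent of $W$ (Section 3). We then estimate many disjoint level sets together. In that setting the Gaussian contraction principle treats all fine resolutions at once. A fixed-point argument returns from many test vectors to one (Sections 4 and 5).

Section 2 reproves, in the form we need, the approximation scheme of [PT]. Penalized projections and the normalization (2) also appear in [DK]. The iteration in Section 6 follows [PT].

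### Notation and standard tools

We write $Ay=(\langle a_i,y\rangle)_i$, and $q'$ is the exponent conjugate to $q$. The vector $g$ is standard Gaussian. For a subspace $E$, $\gamma_E(Q)$ is the standard Gaussian measure of $Q\cap E$ in $E$.

**(T1) Unions.** Suppose a set of vectors of norm at most $r$ is a union of $k$ subsets. Then $\mathbb E\sup\langle g,v\rangle$ over the union exceeds its largest value over one of the subsets by at most $r\sqrt{2\log k}$. For $k$ single vectors, the bound $r\sqrt{2\log k}$ also holds with random signs.

**(T2) Contraction.** If each $\phi_i$ is $L$-Lipschitz, then $\mathbb E\sup_v\sum g_i\phi_i(v_i)\le L\,\mathbb E\sup_v\sum g_iv_i$. The same holds with random signs.

**(T3) Young's inequality.** If all rows and columns of a matrix have $\ell_s$ norm at most $b$, and $1/s+1/q=1+1/r$, then its norm from $\ell_q$ to $\ell_r$ is at most $b$.

**(T4) Anderson's and Royen's inequalities.** For symmetric convex sets, translation does not increase Gaussian measure. Hence $\gamma_E(Q)\ge\gamma_{E'}(Q)$ when $E\subset E'$. Also $\gamma_E(\bigcap_jQ_j)\ge\prod_j\gamma_E(Q_j)$ [Ro].

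**(T5) Regular ellipsoids** [P, Chapter 7]. For each symmetric convex body $Q\subset\mathbb R^M$ there is a centered ellipsoid $\mathcal E$ with the following property. For all $s\ge1$, $Q$ is covered by at most $e^{CM/s}$ translates of $s\mathcal E$, and $\mathcal E$ is covered by at most $e^{CM/s}$ translates of $sQ$. Here $C$ is absolute.

**(T6) Partial coloring** [RR, Theorem 6]. Let $Q\subset\mathbb R^M$ be closed, symmetric and convex, with Gaussian measure at least $e^{-M}$. If $\dim E\ge\beta M$ and $\delta>0$, then $C_{\beta,\delta}Q\cap E\cap[-1,1]^M$ contains a point with at least $(\beta-\delta)M$ coordinates equal to $\pm1$.

In Sections 2–4, $\sigma>0$ is arbitrary, $\Lambda\ge2$, and $C$ depends only on $p$ and $\sigma$ unless indicated otherwise. We often apply a statement with $(\Lambda^b,\sigma/b)$ in place of $(\Lambda,\sigma)$, for a constant $b$. We call this applying it *with a power of $\Lambda$*.

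## 2. Codes

A *code* on a finite set $X$ is a finite collection of *words*. Each word $\rho$ has a support in $X$ and a length $\ell(\rho)\ge1$, and
$$\sum_{\rho:\ x\in\operatorname{supp}\rho}e^{-\ell(\rho)}\le1\qquad(x\in X).\tag{2}$$
A word may carry a function on its support, extended by zero. Shrinking supports and deleting words preserve (2). We always delete words that have empty support or are never used.

The first lemma is the usual tree estimate from cluster expansions.

**Lemma 5.** Give finitely many words a symmetric adjacency relation. Suppose that $D\ge1$ and $\sum_{\rho'\sim\rho}e^{-\ell(\rho')}\le D$ for every $\rho$. Call a nonempty connected set $\pi$ of words a *cluster*, and put $\ell(\pi)=\sum_{\rho\in\pi}(\ell(\rho)+\log(eD))$. Then $\sum_{\pi\ni\rho}e^{-\ell(\pi)}\le e^{-\ell(\rho)}/D$.

*Proof.* Let $Z_k(\rho)$ be the sum restricted to clusters of at most $k$ words. Deleting $\rho$ leaves components that contain distinct neighbors of $\rho$. By induction,
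$$Z_k(\rho)\le\frac{e^{-\ell(\rho)}}{eD}\prod_{\rho'\sim\rho}(1+Z_{k-1}(\rho'))\le\frac{e^{-\ell(\rho)}}D.\qquad\square$$

**Lemma 6.** If $\sum_\rho e^{-\ell(\rho)}\le N\Lambda$ and $h\ge1$, then at most $(e^3\Lambda)^{Nh}$ multisets of words have total length at most $Nh$.

*Proof.* Give $\rho$ the weight $e^{-\ell(\rho)}/\Lambda\le1/2$, and weight multisets multiplicatively. All multisets together weigh at most $e^{2N}$. Each multiset being counted weighs at least $(e\Lambda)^{-Nh}$. $\square$

**Lemma 7.** Let $|a_i|\le1$ for $i\le M$. Let $q\ge2$, $P\ge1$, $J\in\mathbb N$ and $0<u,\omega\le1$. Put
$$r=4qJ,\qquad\Gamma=\frac{2qJP}{u\omega},\qquad P^+=8\Gamma^2.$$
There are a set $I$ missing at most $\omega M$ indices, a symmetric matrix $B\in[-1,1]^{I\times I}$ whose columns have $\ell_r$ norm at most $P^+$, and Euclidean vectors $(a_i^+)_{i\in I}$ with $|a_i^+|\le J^{-1/2}$, with the following property. Whenever $|y|\le1$ and $\|Ay\|_q\le P$, there are $c\in\mathbb R^I$ and $y^+$ such that
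$$\|Ay-Bc-A^+y^+\|_{\ell_\infty(I)}\le3u,$$
$$|\operatorname{supp}c|\le u^{-2},\qquad\|c\|_1\le u^{-1},\qquad|y^+|\le1,\qquad\|A^+y^+\|_{2r}\le P^+.$$

*Proof.* **Projections.** Put $L=2\Gamma$ and $T=4J/\omega$. Define $1/q_m=1/q-(m+1)/r$ for $-1\le m\le J$, so that $q\le q_m\le2q$. Choose $S\subset[M]$ and vectors $v_{im}$ minimizing
$$T|S^c|+\sum_{i=1}^M\sum_{m=0}^J\Big[|a_i-v_{im}|^2+\sum_{l\in S}|\langle a_l,v_{im}\rangle/L|^{q_m}\Big].$$
Comparison with $S=[M]$ and $v=0$ gives $|S^c|\le\omega M/2$. Each $v_{im}$ minimizes its own bracket, whose value $e_{im}$ is at most $1$. Deleting one $l$ from $S$ shows that $\sum_i|\langle a_l,v_{im}\rangle/L|^{q_m}\le T$ for $l\in S$.

The first-order condition is
$$a_i-v_{im}=\sum_{l\in S}E^m_{il}a_l,\qquad E^m_{il}=\frac{q_m}{2L}\operatorname{sgn}\langle a_l,v_{im}\rangle\,|\langle a_l,v_{im}\rangle/L|^{q_m-1}.$$
Pairing it with $v_{im}$ gives $|v_{im}|\le1$. The rows and columns of $E^m$ have $\ell_{q_m'}$ norm at most $qT/L=u/P$. By (T3), for every $x$,
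$$\|(\langle a_i-v_{im},x\rangle)_i\|_r\le(u/P)\|Ax\|_{\ell_{q_{m-1}}(S)}.\tag{3}$$
For $m\ge1$, the $m$th bracket evaluated at $v_{i,m-1}$ is at most $e_{i,m-1}$. Strong convexity gives $|v_{im}-v_{i,m-1}|^2\le e_{i,m-1}-e_{im}$.

Define
$$U_i=J^{-1/2}(v_{i1},\dots,v_{iJ}),\qquad V_i=J^{-1/2}(v_{i0},\dots,v_{i,J-1}),\qquad a_i^+=U_i-V_i.$$
Then $|a_i^+|^2\le1/J$. Taking $x=v_{j,m-1}$ in (3) and averaging over $m$ gives $\|(\langle U_i,V_j\rangle)_{i\in S}\|_r\le2L$ for each $j$.

Put $P_1=4L/\omega$. Delete from $S$ each $i$ with $\|(\langle U_i,V_j\rangle)_{j\in S}\|_r>P_1$. By Markov's inequality there are at most $\omega M/2$ such indices. On the remaining set $I$, the matrix $B_{ij}=\frac12(\langle U_i,V_j\rangle+\langle V_i,U_j\rangle)$ has columns of $\ell_r$ norm at most $P_1$.

**Greedy approximation.** Let $G$ have rows $G_i=\frac12(U_i+V_i,\,U_i-V_i)$ for $i\in I$. Then $|G_i|\le1$ and $GG^\top=B+\frac12A^+A^{+\top}$. Put $T_0=P_1/u$ and $x_0=(J^{-1/2}(y,\dots,y),0)$. By (3), $\|Ay-Gx_0\|_{\ell_r(I)}\le u$. Hence $x_0$ lies in $\mathcal C=\{x:\|Gx\|_{2r}\le T_0\}$.

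Start at $x=x_0$. While some $j$ has $|\langle G_j,x\rangle|>u$, put $\alpha=\langle G_j,x\rangle$, subtract $\alpha G_j$, and project onto $\mathcal C$. The subtraction lowers $|x|^2$ by at least $\alpha^2$. The projection subtracts a normal vector $G^\top b$ with $\langle b,Gx_{\rm new}\rangle=T_0\|b\|_{(2r)'}$, so it lowers $|x|^2$ by at least $2T_0\|b\|_{(2r)'}$.

The process therefore stops at a point $x=x_0-G^\top(c+b_*)$, where $c$ collects the coefficients $\alpha$ and $b_*$ is the sum of the vectors $b$. The vector $c$ has the asserted bounds, and
$$|x|\le1,\qquad\|Gx\|_\infty\le u,\qquad\|b_*\|_{(2r)'}\le1/(2T_0).$$
Let $-y^+$ be the second component of $x$. Then
$$Gx_0=Gx+Bc+Bb_*+A^+y^+.$$
By (T3), $\|Bb_*\|_{2r}\le u/2$, which proves the approximation. Also $\|Bc\|_{2r}\le P_1/u=T_0$. The same identity now gives $\|A^+y^+\|_{2r}\le4T_0\le P^+$. $\square$

**Proposition 8.** Let $|a_i|\le1$ for $i\le M$, $q\ge2$ and $1/\Lambda\le u\le1$. There are a set $I$ missing at most $M/\Lambda$ indices and a code on $I$ with the following property. Each $y$ with $|y|\le1$ and $\|Ay\|_q\le\Lambda$ has a family of words such that:

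- their supports are disjoint and lie in $\{i:|\langle a_i,y\rangle|\ge u/3\}$;
- their sum is within $u$ of $Ay$ in $\ell_\infty(I)$;
- their total length is at most $C_{q,\sigma}u^{-2}\Lambda^\sigma$.

*Proof.* We prove the following by induction on $d$, for all parameters of Lemma 7. If $u(\sqrt J/6)^d\ge1$, then after discarding at most $d\omega M$ indices there is a code in which every $y$ with $|y|\le1$ and $\|Ay\|_q\le P$ has a family with the first two properties. This family has at most $C_du^{-2}$ words and total length at most $C_dqJu^{-2}\log\Gamma$.

A tolerance of at least $1$ requires no words, which covers $d=0$. For the induction step, apply Lemma 7 with tolerance $u_1=u/30$.

Round $c$ toward zero to multiples of $u_1^3$, and erase the entries of $B$ of modulus below $u_1^2$. These changes cost at most $2u_1$ in $\ell_\infty$. Each truncated row or column has at most $(P^+/u_1^2)^r$ nonzero entries, and there are at most $3u_1^{-4}$ possible coefficients. The multiples of truncated columns thus form a code with lengths $CqJ\log\Gamma$, where $C$ is absolute. Each $y$ uses at most $u_1^{-2}$ of these words.

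Apply the induction hypothesis to the vectors $\sqrt J a_i^+$, with exponent $8qJ$, bound $\sqrt JP^+$ and tolerance $\sqrt Ju/6$. After rescaling, this approximates $A^+y^+$ within $u/6$. It uses at most $36C_{d-1}u^{-2}$ words, of total length at most $CC_{d-1}qJu^{-2}\log\Gamma$. Each has support of size at most $(18P^+/u)^{2r}$.

Restrict both codes to the surviving indices. The sum of the two approximations is within $u/3$ of $Ay$. Make two words adjacent when their supports meet. Lemma 5 applies with $D=\Gamma^{CqJ}\ge2$, so the clusters form a code. Let each cluster carry the sum of its words, and remove from its support the indices where this sum has modulus below $2u/3$.

The components of the family used by $y$ now have the first two properties. Clustering adds $CqJ\log\Gamma$ to the length for each word. This completes the induction.

Finally take $P=\Lambda$, $J=\lceil36\Lambda^{\sigma/2}\rceil$, $d=\lceil4/\sigma\rceil$ and $\omega=1/(d\Lambda)$. $\square$

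## 3. Codes for level sets

Put $d=\lceil p/2\rceil$. In the next two lemmas, $K$ may be any subset of the unit ball.

**Lemma 9.** Let $X_i$ be finitely many independent random vectors in the unit ball, possibly deterministic. Suppose $W\ge1$ and $\sum_i\mathbb E|\langle X_i,y\rangle|^p\le W$ for $y\in K$. There is a random symmetric matrix $\Theta$ with entries in $[0,1]$ such that $\sum_j\mathbb E\Theta_{ij}\le2W$ and, for every index set $I$ and $y\in K$,
$$\sum_{i\in I}\langle X_i,y\rangle^{4d}\le4\max_{i\in I}\sum_{j\in I}\Theta_{ij}.$$

*Proof.* Put $\Sigma=\sum_i\mathbb E\,X_i^{\otimes d}(X_i^{\otimes d})^\top$ and $T=(\mathrm{Id}+\Sigma/W)^{-1/2}$. Let $\Phi_i=TX_i^{\otimes d}$ and $\Theta_{ij}=\langle\Phi_i,\Phi_j\rangle^2$. Independence and $T\Sigma T\preceq W\,\mathrm{Id}$ give $\sum_j\mathbb E\Theta_{ij}\le1+W$.

The vector $\psi=T^{-1}y^{\otimes d}$ has $|\psi|^2\le2$, and $\langle X_i,y\rangle^{2d}=\langle\Phi_i^{\otimes2},\psi^{\otimes2}\rangle$. The Gram matrix of $(\Phi_i^{\otimes2})_{i\in I}$ is $(\Theta_{ij})_{i,j\in I}$. Its operator norm is at most its largest row sum. $\square$

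**Lemma 10.** Let $X_{cl}$ be independent random vectors in the unit ball, arranged in $m$ blocks indexed by $c$, each containing at most $\Lambda$ vectors. Suppose $\sum_{c,l}\mathbb E|\langle X_{cl},y\rangle|^p\le\Lambda$ on $K$, and let $1/\Lambda\le u\le1$.

For each outcome one can discard some blocks, at most $m/\Lambda$ in expectation, and find a code on the set of remaining blocks as follows. Each word assigns values $\rho(c,l)$ to the blocks $c$ in its support. Each $y\in K$ has words with disjoint supports, total length at most $Cu^{-2}\Lambda^\sigma$ and total support size at most $\Lambda^C$, whose sum is within $u$ of $\langle X_{cl},y\rangle$ on all remaining blocks.

*Proof.* Discard the vectors whose row sum in Lemma 9 exceeds $4\Lambda^3$. Their expected number is at most $m/(2\Lambda)$. On the others, the evaluations of each $y\in K$ have $\ell_{4d}$ norm at most $\Lambda^3$. Apply Proposition 8 with $(\Lambda^3,\sigma/6)$. This discards at most $m/(2\Lambda)$ more vectors. Discard every block that has lost a vector.

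The words of each $y$ have total support size at most $(3\Lambda^3/u)^{4d}$. Make words adjacent when they meet a common block, and apply Lemma 5 with $D=\Lambda^C\ge\Lambda$. The clusters satisfy (2) on blocks, and total lengths grow by a factor of at most $C\log\Lambda$. $\square$

This proof bounds the number of discarded blocks by a measurable variable. No measurable choice of the code will be needed.

From now through Section 5, $a_i$, $W$ and $K$ are as in Theorem 4. Put
$$H_\tau(y)=\{i:|\langle a_i,y\rangle|\ge\tau\},\qquad\text{so that }|H_\tau(y)|\le\tau^{-p}W\text{ for }y\in K.$$

**Lemma 11.** Let $1/\Lambda\le\tau\le1$. There are numbers $1\le\mu,\delta^{-1}\le\Lambda^C$, a set $I$ missing at most $M/\Lambda$ indices, and *cells* $\Omega_c\subset I$ such that:

- $\delta W\le|\Omega_c|\le\Lambda^pW$, and each index lies in at most $\mu$ cells;
- for each $y\in K$, the cells with $|\Omega_c\cap H_\tau(y)|\ge\delta W$ cover all but at most $W/\Lambda$ elements of $H_\tau(y)\cap I$.

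*Proof.* Apply Lemma 9 to the $a_i$ and put $\alpha=\tau^{4d}/8$. Call an ordered pair $(i,j)$ *linked* if $i=j$ or $\Theta_{ij}\ge\alpha$. There are at most $3MW/\alpha$ linked pairs.

If $k$ distinct elements of $H_\tau(y)$ are pairwise unlinked, then $8\alpha k\le4(1+\alpha k)$, so $k\le1/\alpha$. By Turán's theorem, every $S\subset H_\tau(y)$ contains at least $\alpha|S|^2$ linked pairs.

Choose cells greedily. Whenever some $H_\tau(y)$ contains more than $\alpha W^2/(2\Lambda^2)$ linked pairs that lie in no earlier cell, make it a cell. This produces at most $6\Lambda^2M/(\alpha^2W)$ cells. Remove the indices lying in more than $\mu=6\Lambda^{p+3}/\alpha^2$ cells. There are at most $M/\Lambda$ of them.

Put $\delta=\alpha/(2\mu\Lambda)$, and let $S$ be the uncovered set in the statement. Counting its linked pairs gives
$$\alpha|S|^2\le\frac{\alpha W^2}{2\Lambda^2}+|S|\mu\delta W.$$
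Hence $|S|\le W/\Lambda$. Cells with fewer than $\delta W$ elements are never used, and we drop them. $\square$

In the next proposition, words are regarded as sets. The words of one $y$ may overlap. Their total length does not depend on $W$.

**Proposition 12.** Let $\tau,u\ge1/\Lambda$ and $\tau+u\le1$. There are a set $I$ missing at most $3M/\Lambda$ indices and a code on $[M]$ whose words have sizes between $\Lambda^{-C}W$ and $\Lambda^CW$, with the following property. Each $y\in K$ has words of total length at most $Cu^{-2}\Lambda^\sigma$ whose union $U(y)$ satisfies
$$|(H_{\tau+u}(y)\cap I)\setminus U(y)|+|U(y)\setminus H_\tau(y)|\le2W/\Lambda.\tag{4}$$

*Proof.* Take the cells of Lemma 11 at height $\tau+u$. There are at most $\mu M/(\delta W)$ of them. Put $u_1=u/6$ and $\delta_1=\delta/(4\mu\Lambda^{p+1})$.

From each cell draw $L$ independent uniform rows $X_{cl}$. Call a cell *faithful* if, for all $|x|\le2$,
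$$\max_l|\langle X_{cl},x\rangle|\le2u_1\quad\Longrightarrow\quad|\{i\in\Omega_c:|\langle a_i,x\rangle|>3u_1\}|\le\delta_1W.$$
Let $\phi(z)=\min\{1,(|z|/u_1-2)_+\}$. Symmetrization and (T2) give
$$\mathbb E\sup_{|x|\le2}\Big(\frac1{|\Omega_c|}\sum_{i\in\Omega_c}\phi(\langle a_i,x\rangle)-\frac1L\sum_l\phi(\langle X_{cl},x\rangle)\Big)\le\frac4{u_1\sqrt L}.$$
The supremum is nonnegative, and it exceeds $\delta_1\Lambda^{-p}$ for an unfaithful cell. So for a suitable $L\le\Lambda^C$, the unfaithful cells contain at most $M/\Lambda$ indices in expectation.

We also have $\sum_{c,l}\mathbb E|\langle X_{cl},y\rangle|^p\le L\mu/\delta$ on $K$. Apply Lemma 10 at tolerance $u_1$, with a power of $\Lambda$ so large that its discarded cells contain at most $M/\Lambda$ indices in expectation.

Fix an outcome in which the unfaithful and discarded cells together contain at most $2M/\Lambda$ indices. Remove these indices from $I$ and drop these cells. Leave the other cells unchanged.

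For each word $\rho$, fix one $y_\rho\in K$ that uses it. For $c\in\operatorname{supp}\rho$, put $T_{\rho c}=\Omega_c\cap H_{\tau+3u_1}(y_\rho)$ if this set has at least $\delta W/2$ elements, and $T_{\rho c}=\varnothing$ otherwise. Replace $\rho$ by the set $\bigcup_cT_{\rho c}$, with length $\ell(\rho)+\log\mu$. These sets form a code on $[M]$.

Suppose $y$ uses $\rho$ and $c\in\operatorname{supp}\rho$. By faithfulness, $|\langle a_i,y-y_\rho\rangle|\le3u_1$ on $\Omega_c$ outside a set $Z_c$ of at most $\delta_1W$ indices. There are two consequences.

1. If $T_{\rho c}\ne\varnothing$, then $T_{\rho c}\setminus Z_c\subset H_\tau(y)$. So $\Omega_c$ contains at least $\delta W/4$ elements of $H_\tau(y)$. There are at most $4\mu\Lambda^p/\delta$ such cells, and their sets $Z_c$ have total size at most $W/\Lambda$.
2. If a remaining cell has $|\Omega_c\cap H_{\tau+u}(y)|\ge\delta W$, then faithfulness with $x=y$ puts $c$ in the support of a word $\rho$ of $y$. The set $T_{\rho c}$ is then nonempty and contains $(\Omega_c\cap H_{\tau+u}(y))\setminus Z_c$.

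Together with Lemma 11, these prove (4). Each nonempty word has at least $\delta W/2$ elements and lies in some $U(y)$, which gives the size bounds. $\square$

## 4. Three lemmas for the Gaussian estimate

The first lemma bounds the linear process that remains after contraction.

**Lemma 13.** Let $N\in\mathbb N$, $1/\Lambda\le t\le1$, $w\ge W/\Lambda$ and $m\le N\Lambda$. Let $T_1,\dots,T_m\subset[M]$ be disjoint, with $|T_c|\le w$ and $\sum_c|T_c|\le Nw$. Let $\mathcal Z$ consist of the tuples $(y_c)\in K^m$ that take at most $N$ distinct values and satisfy $\sum_c\sum_{i\in T_c}\langle a_i,y_c\rangle^2\le t^2Nw$. Then
$$\mathbb E\sup_{\mathcal Z}\sum_c\sum_{i\in T_c}g_i\langle a_i,y_c\rangle\le C\Lambda^\sigma N\sqrt w\,\big(1+t\sqrt{m/N}\big).$$

*Proof.* **Splitting the Gaussian vectors.** Drop the empty sets $T_c$. Put $L=\lceil\Lambda^5\rceil$ and $n_c=\lceil L|T_c|/w\rceil$. Then $n_c\le L$ and $\sum_cn_c\le2NL$.

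Let $\zeta_{cl}$, $l\le n_c$, be independent centered Gaussian vectors with covariance $\frac L{wn_c}\sum_{i\in T_c}a_ia_i^\top$. This matrix has trace at most $1$. With independent random signs $\xi_{cl}$, the expectation in the statement equals
$$\sqrt{w/L}\ \mathbb E\sup_{\mathcal Z}\sum_{c,l}\xi_{cl}\langle\zeta_{cl},y_c\rangle.\tag{5}$$

Put $R^2=\sup_{\mathcal Z}\sum_{c,l}\langle\zeta_{cl},y_c\rangle^2$. Since $\mathbb E|\zeta_{cl}|^4\le3$,
$$\mathbb ER^2\le t^2NL+\sum_c\mathbb E\Big\|\sum_l(\zeta_{cl}\zeta_{cl}^\top-\mathbb E\zeta_{cl}\zeta_{cl}^\top)\Big\|_{\rm HS}\le t^2NL+\sqrt{6mNL}\le4t^2NL.\tag{6}$$
Jensen's inequality and the disjointness of the $T_c$ give, for $y\in K$,
$$\sum_{c,l}\mathbb E|\langle\zeta_{cl},y\rangle|^p\le CLW/w\le CL\Lambda.$$

**Bad blocks.** Put $X_{cl}=\Lambda^{-\sigma}\zeta_{cl}\mathbf 1_{\{|\zeta_{cl}|\le\Lambda^\sigma\}}$. Let $u_k=2^{-k}t$ for $0\le k\le k_0$, where $k_0$ is the first index with $u_{k_0}\le L^{-1/2}$. Apply Lemma 10 at each tolerance $u_k$, with a large power of $\Lambda$.

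Call a block *bad* if it is discarded at some tolerance or contains a vector with $|\zeta_{cl}|>\Lambda^\sigma$. By Lemma 10 and Gaussian moment bounds, the expected number of bad blocks is at most $CmL^{-3}$. They therefore contain at most $CN/L$ vectors in expectation. Since $\mathbb E\sum|\zeta_{cl}|^2\le2NL$, Cauchy–Schwarz bounds their contribution to the expectation in (5) by $CN$.

**Good blocks.** Condition on all the $\zeta_{cl}$. For a tuple in $\mathcal Z$, let $x=(\langle X_{cl},y_c\rangle)$ on the good blocks. Approximate $x$ on block $c$ by the word of $y_c$, at tolerance $u_k$, whose support contains $c$. Use zero if there is no such word. This gives $x^{(k)}$ with $\|x-x^{(k)}\|_\infty\le u_k$.

To specify $x^{(k)}$, first give the multiset of words used by the at most $N$ distinct values in the tuple. By (2), $\sum_\rho e^{-\ell(\rho)}\le m\le N\Lambda$, so Lemma 6 counts these multisets.

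Next, for each block $c$, choose zero or one of the $r_c$ members whose support contains $c$. Since $\sum_cr_c\le N\Lambda^C$, the number of choices is at most $\prod_c(1+r_c)\le\Lambda^{Cm}e^N$. Thus the logarithm of the number of possible $x^{(k)}$ is at most
$$C\Lambda^{2\sigma}(Nu_k^{-2}+m).$$
Moreover,
$$|x^{(0)}|\le R+t\sqrt{2NL},\qquad|x^{(k)}-x^{(k-1)}|\le3u_k\sqrt{2NL},\qquad\|x-x^{(k_0)}\|_1\le2N\sqrt L.$$
Apply (T1) to $x^{(0)}$ and to each of the $k_0\le C\log\Lambda$ increments, and then use (6). This gives
$$\mathbb E\sup\langle\xi,x\rangle\le C\Lambda^{2\sigma}N\sqrt L\,\big(1+t\sqrt{m/N}\big).$$
Multiply by $\Lambda^\sigma\sqrt{w/L}$, add the bad blocks, and replace $\sigma$ by $\sigma/3$. $\square$

The next lemma passes from many disjoint pieces to a single test vector.

**Lemma 14.** Let $(v_y)_{y\in K}$ be a bounded family in $\mathbb R^M$, and let $S_y\subset[M]$ satisfy $|S_y|\le b$. For $N\in\mathbb N$ and $z\in\mathbb R^M$, put
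$$G(z)=\sup_{y_k\in K,\ \xi_k=\pm1}\ \sum_{k=1}^N\xi_k\sum_{i\notin\bigcup_{k'\ne k}S_{y_{k'}}}z_iv_{y_k}(i).$$
For each $z$ there is $\vartheta\in[0,1]^M$ with
$$\sum_i(1-\vartheta_i)\le(N-1)b,\qquad\sup_{y\in K}\Big|\sum_i\vartheta_iz_iv_y(i)\Big|\le G(z)/N.$$

*Proof.* By compactness of $[0,1]^M$, we may assume that $K$ is finite. For a probability $\nu$ on $K\times\{\pm1\}$, put
$$\vartheta_i(\nu)=\big(1-\nu\{(y,\xi):i\in S_y\}\big)^{N-1}.$$
Bernoulli's inequality gives the first bound for every $\nu$.

The payoffs $\xi\sum_i\vartheta_i(\nu)z_iv_y(i)$ are continuous in $\nu$. By Kakutani's fixed-point theorem, some $\nu$ is supported on the pairs $(y,\xi)$ that maximize this payoff. Draw $N$ independent pairs from $\nu$. The expected value of the sum defining $G(z)$ is exactly $N$ times the maximal payoff. $\square$

**Lemma 15.** Let $Q\subset\mathbb R^M$ be closed, symmetric and convex, with nonempty interior. Suppose $0<\eta\le1/8$ and $\mathbb P\{\operatorname{dist}(g,Q)^2\le\eta M\}\ge1-3\eta$. Then some subspace $E$ satisfies
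$$\operatorname{codim}E\le C\eta M,\qquad\gamma_E(2\eta^{-3}Q)\ge e^{-C\eta M},$$
where $C$ is absolute.

*Proof.* Intersect $Q$ with a ball so large that the probability remains at least $1-4\eta$. Take $\mathcal E$ from (T5), and put $r=\sqrt{\eta M}$. By (T5) and (T4),
$$\mathbb P\{g\in\eta^{-1}\mathcal E+rB_2^M\}\ge(1-4\eta)e^{-C\eta M}\ge e^{-C'\eta M}.$$
Let $F$ be spanned by the axes of $\eta^{-1}\mathcal E$ of half-length at most $r$. The left side is at most
$$\mathbb P\{|P_Fg|\le2r\}\le e^{2r^2}2^{-\dim F/2}.$$
Hence $\dim F\le C\eta M$.

Put $E=F^\perp$. The ball of radius $\sqrt{M/\eta}$ in $E$ has $\gamma_E$-measure at least $1-\eta$ and lies in $\eta^{-2}\mathcal E$. So it is covered by $e^{C\eta M}$ translates of $\eta^{-3}Q$. Each translate meets $E$ inside a translate of $(2\eta^{-3}Q)\cap E$. Now apply (T4). $\square$

## 5. Proof of Theorem 4

Fix $\sigma=(1/2-1/p)/12$. For $t=1,\frac12,\frac14,\dots$, put
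$$f_t(x)=|x|^p\big(1-|\log_2(|x|/t)|\big)_+,\qquad f_t(0)=0.$$
Then $\sum_tf_t(x)=|x|^p$ on $[-1,1]$. The function $f_t$ vanishes for $|x|\le t/2$, is at most $(2t)^p$, and is $Ct^{p-1}$-Lipschitz.

Let $\Lambda_*\ge8^{1/\sigma}$ be chosen at the end. The constants $C$ do not depend on it. Suppressing $t$ from the notation, put
$$\Lambda_j=\Lambda_*2^j/t,\qquad\tau_j=\frac t2-\frac t{4(j+1)}.$$
For each $t$ and $j\ge1$, apply Proposition 12 with $\Lambda=\Lambda_j$, $\tau=\tau_{j-1}$ and $u=\tau_j-\tau_{j-1}=t/(4j(j+1))$. We call the resulting words *words of stage $j$*.

Let $I$ be the intersection of the retained sets over all $t$ and $j$. It misses at most $CM/\Lambda_*$ indices. For a given $t$, the words of $y$ from stages $1,\dots,j$ have total length at most $h_j=Ct^{-2}\Lambda_j^{2\sigma}$.

### Step 1. An exact decomposition

Fix $t$. Two words of stage at most $j$ are *$j$-adjacent* if they share more than $W/(\Lambda_jh_j^2)$ indices. This threshold decreases with $j$. For a set $\pi$ of words, let $S(\pi)$ be their union.

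For any family $\mathcal W$ of words, make the following definitions.

- Its *$j$-clusters* are the components, under $j$-adjacency, of its words of stage at most $j$.
- $U_j$ is the union of its words of stage exactly $j$.
- $O_j$ is the set of indices lying in $S(\pi)$ for at least two $j$-clusters $\pi$.
- $V_j[\mathcal W]=\big(I\cap(U_j\setminus O_j)\big)\setminus\bigcup_{k<j}(U_k\setminus O_k)$.

We claim that, with $\pi,\pi'$ ranging over the $j$-clusters of $\mathcal W$,
$$V_j[\mathcal W]=\bigsqcup_\pi\Big(V_j[\pi]\setminus\bigcup_{\pi'\ne\pi}S(\pi')\Big).\tag{7}$$
Both sides contain only indices $i$ that lie in exactly one $S(\pi)$. For such an $i$, every word of stage at most $j$ containing $i$ belongs to $\pi$. For $k\le j$, every $k$-cluster lies inside a $j$-cluster. Hence membership of $i$ in each $U_k$ and $O_k$ is the same for $\mathcal W$ and for $\pi$. This proves (7).

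Write $V_j(y)$, $U_j(y)$ and $O_j(y)$ for these sets when $\mathcal W$ is the family of words of $y$. That family has at most $h_j$ words of stage at most $j$, so $|O_j(y)|\le W/\Lambda_j$.

Once $\Lambda_j>2W$, the set $O_j(y)$ and the error sets in (4) are empty. The disjoint sets $V_j(y)$ therefore cover $H_{t/2}(y)\cap I$. Putting $v^{t,j}_y(i)=f_t(\langle a_i,y\rangle)\mathbf 1_{V_j(y)}(i)$, we obtain
$$|\langle a_i,y\rangle|^p=\sum_{t,j}v^{t,j}_y(i)\qquad(i\in I,\ y\in K).\tag{8}$$

We have $|V_1(y)|\le Ct^{-p}W$. For $j\ge2$,
$$V_j(y)\subset\big(U_j(y)\setminus H_{\tau_{j-1}}(y)\big)\cup\big((H_{\tau_{j-1}}(y)\cap I)\setminus U_{j-1}(y)\big)\cup O_{j-1}(y).$$
By (4), $|V_j(y)|\le Ct^{-p}2^{-j}W$ for all $j$. Hölder's inequality now gives
$$|V_j(y)|\le w,\qquad\sum_{i\in V_j(y)}\langle a_i,y\rangle^2\le t^2w,\qquad\text{where }w=Ct^{-p}2^{-j(1-2/p)}W.\tag{9}$$

### Step 2. One term of the decomposition

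Fix $t$ and $j$, and write $\Lambda=\Lambda_j$, $h=h_j$ and $v_y=v_y^{t,j}$. Let $S_y$ be the union of the words of $y$ of stage at most $j$. Then $|S_y|\le\Lambda^bW$ for a constant $b$. Let $G$ be as in Lemma 14, with
$$N=\lceil M/(\Lambda^{b+1}W)\rceil.$$

By (2) and the size bounds in Proposition 12, the words of stage at most $j$ satisfy
$$\sum_{\rho'\sim\rho}e^{-\ell(\rho')}\le\frac{\Lambda h^2}W\,j|\rho|\le\Lambda^C,\qquad\sum_\rho e^{-\ell(\rho)}\le\frac{jM\Lambda^C}W\le N\Lambda^{C'}.$$
Lemma 5 therefore gives lengths to the clusters with $\sum_\pi e^{-\ell(\pi)}\le N\Lambda^C$. The $j$-clusters of each $y$ have total length at most $Ch\log\Lambda$.

The *type* of a tuple $(y_k,\xi_k)_{k\le N}$ is the multiset of pairs $(\pi,\xi_k)$, where $k\le N$ and $\pi$ is a $j$-cluster of $y_k$. The type does not record which clusters come from the same $y_k$. By Lemma 6, there are at most $\exp(CNh\log^2\Lambda)$ types.

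Fix a type that occurs, and list it as $(\pi_c,\xi'_c)_{c\le m}$, where $m\le Nh$. It determines the disjoint sets
$$T_c=V_j[\pi_c]\setminus\bigcup_{c'\ne c}S(\pi_{c'}).$$
For a tuple of this type, let $k(c)$ be the index from which member $c$ comes. By (7), the set $V_j(y_k)\setminus\bigcup_{k'\ne k}S_{y_{k'}}$ is the union of the $T_c$ with $k(c)=k$. So the sum defining $G(g)$ equals
$$\sum_c\xi'_c\sum_{i\in T_c}g_if_t(\langle a_i,y_{k(c)}\rangle).\tag{10}$$

By (9), the sets $T_c$ and the tuples $(y_{k(c)})_c$ satisfy the hypotheses of Lemma 13, used with a power of $\Lambda$. By (T2) and that lemma, the expected supremum of (10) over one type is at most
$$Ct^{p-1}\Lambda^\sigma N\sqrt w\,(1+t\sqrt h).$$
The coefficient vector in (10) has norm at most $(2t)^p\sqrt{Nw}$. By (T1), taking all types adds at most $Ct^pN\sqrt{wh}\log\Lambda$. Consequently
$$\frac{\mathbb EG(g)}N\le\lambda_{t,j}:=C\Lambda^{2\sigma}\,t^{p/2-1}\,2^{-j(1/2-1/p)}\sqrt W.\tag{11}$$

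Apply Lemma 14 with $z=g$, and put $g'_i=\vartheta_ig_i$. Since $\sum_i(1-\vartheta_i)\le M/\Lambda$,
$$|g-g'|^2\le(M/\Lambda)^{1/2}\Big(\sum_ig_i^4\Big)^{1/2}.$$
Put $\eta=\eta_{t,j}=\Lambda^{-\sigma}$. The right side has mean at most $2\eta^2M$. By Markov's inequality and (11), with probability at least $1-3\eta$,
$$|g-g'|^2\le\eta M\qquad\text{and}\qquad\sup_y|\langle g',v_y\rangle|\le\lambda_{t,j}/\eta.$$
Lemma 15 now gives a subspace $E_{t,j}$ of codimension at most $C\eta_{t,j}M$ such that $\gamma_{E_{t,j}}(Q_{t,j})\ge e^{-C\eta_{t,j}M}$, where
$$Q_{t,j}=\Big\{z:\sup_{y\in K}|\langle z,v^{t,j}_y\rangle|\le2\eta_{t,j}^{-4}\lambda_{t,j}\Big\}.$$

### Step 3. Summation

Since $6\sigma<1/2-1/p<p/2-1$,
$$\sum_{t,j}\eta_{t,j}\le C\Lambda_*^{-\sigma},\qquad\sum_{t,j}\eta_{t,j}^{-4}\lambda_{t,j}\le C\Lambda_*^{6\sigma}\sqrt W.\tag{12}$$
Let $E$ be the intersection of the given subspace, the coordinate subspace $\mathbb R^I$, and all the $E_{t,j}$. Put $Q=\bigcap Q_{t,j}$. Choose $\Lambda_*$ large in terms of $p$ and $\beta$. By (12) and (T4), $\dim E\ge3\beta M/4$ and $\gamma_E(Q)\ge e^{-M}$.

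Apply (T6) to $(Q\cap E)+E^\perp$ and the subspace $E$. This gives $\chi\in C_\beta Q\cap E\cap[-1,1]^M$ with at least $\beta M/2$ coordinates equal to $\pm1$. Equations (8) and (12) give the discrepancy bound. $\square$

## 6. Proofs of Theorem 1 and Corollary 3

Consider real forms first. If they all vanish, the conic Carathéodory theorem gives support at most $s$. Otherwise, after passing to a quotient, they span $\mathbb R^r$ with $1\le r\le n$.

Lewis's theorem [L] provides coordinates in which
$$\sum_i|a_i|^{p-2}a_ia_i^\top=(B/r)\,\mathrm{Id},\qquad B=\sum_i|a_i|^p.$$
Jensen's inequality then gives $F(y)\ge Br^{-p/2}|y|^p$.

Suppose $N$ exceeds the bound in Theorem 1. Put $b=16B/(\theta N)$. Replace $a_i$ by $k_i=\max\{1,\lceil|a_i|^p/b\rceil\}$ copies of $a_i/(k_ib)^{1/p}$, each with cost $c_i/k_i$. This gives $M$ vectors in the unit ball, with $N\le M\le(1+\theta/16)N$. Their moment function satisfies
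$$F(y)/b\ge W|y|^p,\qquad W=\frac{\theta N}{16r^{p/2}}\ge1.$$
In particular, every $y$ with $F(y)/b=W$ lies in $K$.

The vectors $\chi$ that annihilate the costs form a subspace of dimension at least $M-s\ge\theta M/2$. Apply Theorem 4 in this subspace. Change the sign of $\chi$ if necessary, so that at least $\theta M/8$ coordinates equal $-1$.

Give each original form the average of $1+\chi$ over its copies. These weights are nonnegative and preserve the total cost. By homogeneity, they change $F$ by a relative error of at most $C_{p,\theta}\sqrt{n^{p/2}/N}$. The number of surviving forms is at most
$$(1-\theta/8)(1+\theta/16)N\le(1-\theta/16)N.$$

Absorb the weights into the forms and costs, and repeat until the stated bound is reached. Read backwards, the bounds on the relative errors decrease geometrically. Their sum is at most $\varepsilon/2$ when the constant in Theorem 1 is large enough. This proves (1).

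For complex forms, apply the real result to $\operatorname{Re}a_i$ in dimension $2n$. Test at $e^{i\varphi}y$ and average over $\varphi$. This proves Theorem 1.

For the embedding in Corollary 3, approximate a basis by simple functions to reduce to a subspace of some $\ell_p^N$. Then apply Theorem 1 with $s=0$ and accuracy $\varepsilon/10$.

For the operator statement, take any finite family $(x_i)$ in the domain. Apply Theorem 1 to the forms $\varphi\mapsto\varphi(x_i)$ on the dual space, with costs $\|Tx_i\|^p$. Passing to the vectors $w_i^{1/p}x_i$ preserves $\sum\|Tx_i\|^p$. It increases $\sup_{\|\varphi\|\le1}\sum|\varphi(x_i)|^p$ by a factor of at most $1+\varepsilon$. $\square$

## 7. Proof of Theorem 2

It remains to prove the lower bound, for which we use real forms. Let $c_1=c_1(p)\le1/2$ be a small constant, fixed below.

For $\varepsilon\ge c_1$, the classical example suffices. Take a family with $\frac12|y|^p\le F(y)\le2|y|^p$ on $\mathbb R^n$. If (1) holds, then each $w_i|a_i|^p\le3$. Averaging over the sphere gives $\sum_iw_i|a_i|^p\ge c_pn^{p/2}$.

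Now let $n^{-1/2}\le\varepsilon\le c_1$. As in [SZ], we tensor with nearly orthogonal vectors. We then choose the input weights by a volume argument.

**The vectors.** Put $W=\lfloor(c_1/\varepsilon)^2\rfloor$, $l=\lfloor n/(2W)\rfloor$ and $k=lW$. Then $1\le W\le n/4\le k\le n/2$. Put $R=\lceil\alpha k^{p/2}\rceil$, where $\alpha=\alpha(p)$ is small, and $N=RW$.

For $c\le R$, choose independent uniform unit vectors $u_c\in\mathbb R^k$ and $v_c\in\mathbb R^l$. Define vectors of $\mathbb R^{2k}\subset\mathbb R^n$ by
$$a_{cj}=(u_c,\ e_j\otimes v_c)\quad(j\le W),\qquad y_{c,\xi}=(u_c,\ W^{-1/2}\xi\otimes v_c)\quad(\xi\in\{\pm1\}^W).$$
Put $\rho_{cc'}=\langle u_c,u_{c'}\rangle$ and $\tau_{cc'}=W^{-1/2}\langle v_c,v_{c'}\rangle$. Define symmetric matrices
$$D^\pm_{cc'}=\tfrac12\big(|\rho_{cc'}+\tau_{cc'}|^p\pm|\rho_{cc'}-\tau_{cc'}|^p\big).$$
For $c\ne c'$, spherical moment bounds give $\mathbb ED^+_{cc'}\le C_pk^{-p/2}$ and $\mathbb E(D^-_{cc'})^2\le C_pk^{-p}$. Since $R-1\le\alpha k^{p/2}$ and $k\ge W$, for small $\alpha$ we can fix an outcome with
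$$\sum_{c,c'}D^+_{cc'}\le C_1R,\qquad\sum_{c\ne c'}(D^-_{cc'})^2\le\frac R{16W}.$$
Here $C_1$ depends only on $p$.

The diagonal entries of $D^-$ are equal to one another and are at least $W^{-1/2}$. Hence at least $3R/4$ eigenvalues of $D^-$ are at least $1/(2\sqrt W)$. Let $E$ be the corresponding spectral subspace of $\mathbf D=D^-\otimes\mathrm{Id}_W$. Then $\dim E\ge3N/4$.

For $z\in\mathbb R^N$,
$$F_z(y_{c,\xi})-F_z(y_{c,-\xi})=2\sum_j\xi_j(\mathbf Dz)_{cj},\qquad F(y_{c,\xi})+F(y_{c,-\xi})=2W\sum_{c'}D^+_{cc'}.$$
Choosing $\xi$ separately for each $c$ shows that
$$|F_z|\le\varepsilon F\quad\Longrightarrow\quad\|\mathbf Dz\|_1\le C_1\varepsilon N.\tag{13}$$

**The input weights.** Call $b\in[0,1]^N$ *compressible* if $|F_w-F_b|\le\varepsilon F_b$ for some $w$ whose support $S$ has at most $N/4$ elements. Since $F_b\le F$, (13) then applies to $z=w-b$.

Round $\mathbf Dz/(C_1\varepsilon)$ toward zero to an integer vector $x$. Then $\|x\|_1\le N$ and $|\mathbf Dz-C_1\varepsilon x|\le C_1\varepsilon\sqrt N$. There are at most $2^N\cdot8^N$ possible pairs $(S,x)$.

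Let $P_S$ be the orthogonal projection onto $\{v\in E:v|_S=0\}$. It has rank at least $N/2$, and $P_Sw=0$. Choose $c_1$ so that $2C_1c_1\le\delta:=10^{-5}$. Inverting $\mathbf D$ on $E$ and then projecting gives
$$|P_Sb-z_{S,x}|\le2C_1\varepsilon\sqrt{WN}\le\delta\sqrt N,$$
where $z_{S,x}$ lies in the range of $P_S$ and depends only on $(S,x)$.

For $b\in[0,1]^N$ satisfying this inequality,
$$1\le\exp\Big(N-\frac{|P_Sb-z_{S,x}|^2}{2\delta^2}-\frac{|b-P_Sb|^2}2\Big).$$
Integrating over $\mathbb R^N$ bounds the volume of these $b$ by $(2\pi e^2\delta)^{N/2}$. So the compressible vectors lie in a set of volume at most $16^N(2\pi e^2\delta)^{N/2}<1$.

Choose $b\in[0,1]^N$ that is not compressible. For the forms $b_{cj}^{1/p}a_{cj}$, any weights satisfying (1) have more than $N/4\ge c_p\varepsilon^{-2}n^{p/2}$ nonzero entries. $\square$
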